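# Shock Development for the Einstein–Euler Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a solution of the Einstein–Euler equations in 3+1 dimensions continues past a nondegenerate gradient singularity of the fluid, as a weak solution containing a shock. No symmetry is assumed, and the flow may carry vorticity and variable entropy. The shock is born with zero strength, satisfies the full Rankine–Hugoniot conditions, and produces entropy. The metric stays $C^{1,1}$ in wave coordinates, even where the shock is born. When the singular surface is a torus, the continuation is unique in a class of conormal solutions. Gravitational waves outrun the shock, so neither the state ahead of it nor the sound cone behind it is known in advance. We construct approximate solutions to infinite order and correct them by an energy estimate that remains valid as the shock strength tends to zero.

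## 1. Introduction

We study a perfect fluid coupled to gravity:
$$\mathrm{Ric}-\tfrac12Rg=\kappa\mathbf T,\qquad \nabla_\alpha \mathbf T^{\alpha\beta}=0,\qquad \nabla_\alpha(\mathfrak n v^\alpha)=0,\qquad \mathbf T^{\alpha\beta}=(\varrho+p)v^\alpha v^\beta+pg^{\alpha\beta}.\tag{1.1}$$
Here $v$ is the four-velocity, $p$ the pressure, $s$ the entropy per particle, and $\kappa\ge0$. The energy density $\varrho$, number density $\mathfrak n$ and temperature $\theta$ are smooth functions of $(p,s)$ obeying the first law of thermodynamics. We assume $\mathfrak n,\theta,\varrho+p>0$ and that the sound speed satisfies $0<c<1$.

For $\kappa=0$ on Minkowski space, Yu [26] bounded the time of classical existence from below for rough data. That time is finite in general, because sound waves steepen [8]. The *shock development problem* asks for the physical continuation of the solution beyond this breakdown. We treat it for the coupled system (1.1), starting from the following singularity.

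**Definition 1.1 (Nondegenerate crease).** Consider a smooth solution of (1.1) in wave coordinates, defined on the side $t<0$ of a neighborhood of $\Gamma=\{t=x=0\}$. Here $(t,x,y)$ is a second chart, smoothly related to the wave coordinates across $t=0$, and $y$ ranges over a disc or over $\mathbb T^2$. Define $u$ by
$$x=u^3-tu.$$
We call $\Gamma$ a *nondegenerate crease* if:

1. $g,\partial g,p,s,v$ are smooth functions of $(t,u,y)$ up to $t=0$;
2. $\partial_u(p,s,v)\ne0$ on $\Gamma$;
3. $\{t=0\}$ is spacelike.

The crease is *closed* if $y\in\mathbb T^2$.

Shock formation is usually described by acoustical coordinates in which the solution stays smooth while a Jacobian $\mu$ vanishes. Near a point where $\mu=\mu_u=0$, $\mu_t<0$ and $\mu_{uu}>0$, Whitney's cusp theorem gives the normal form above.

**Theorem 1.2 (Main theorem).** *Let $\Gamma$ be a nondegenerate crease. Near each point of $\Gamma$, and near all of $\Gamma$ if it is closed, the solution extends to $t>0$ with the following properties.*

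1. *The metric is $C^{1,1}$ in wave coordinates and the fluid variables are bounded. Einstein's equations hold almost everywhere, and the conservation laws hold in distributions.*
2. *Five hypersurfaces, smooth for $t>0$, issue from $\Gamma$: a shock $x=\phi(t,y)=O(t^2)$, two light cones, the hypersurface swept out by the flow lines, and the sound cone moving away from the shock. The solution is smooth off them, and up to the shock from both sides. Across the other four, the fluid variables are locally Lipschitz for $t>0$.*
3. *The shock satisfies the Rankine–Hugoniot conditions and Lax's inequalities. The pressure jump has size $\approx t^{1/2}$. The entropy of a particle crossing the shock increases by $\approx t^{3/2}$.*
4. *If $\Gamma$ is closed, the extension is unique near $\Gamma$ among solutions in wave gauge that are regular developments in the sense of Definition 3.3.*

As in [9], the crease is the datum of the problem. Section 9 constructs creases without symmetry for every $\kappa>0$. We do not prove that they arise from an open set of smooth data, and we do not determine the sharp regularity across the four weak singularities.

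### 1.1 Overview of Previous Results

Stable shock formation for irrotational relativistic fluids is due to Christodoulou [8]. For the classical Euler equations with vorticity and entropy, see Luk–Speck [16]. The crease and the nearby boundary of the classical development were described by Abbrescia–Speck [1, 2] and Shkoller–Vicol [22]. The relativistic problems are surveyed in [3].

Shock development was established in one dimension by Lebaud [14], in spherical symmetry by Yin [24] and Christodoulou–Lisibach [10], and in azimuthal symmetry by Buckmaster–Drivas–Shkoller–Vicol [6]. Without symmetry, Yin–Zhu [25] treated scalar equations. The closest earlier work is Christodoulou's solution [9] of the *restricted* problem, in which the background is flat and the entropy and vorticity created by the shock are neglected.

Shocks already present in the data were treated by Majda [17], and uniformly in their strength by Métivier [18] and Francheteau–Métivier [11]. With gravity, the published theory of shocks that we know assumes symmetry [12, 15, 21].

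### 1.2 A Brief Overview of the Strategy of the Proof

We first solve the problem up to errors $O(t^\infty)$, using only transport equations. We then correct this approximation in norms weighted by $t^{-\gamma}$, with $\gamma$ large. Pairing high-order approximants with singular weights is an idea of [9]. It allows us to absorb any error term with a coefficient $O(1/t)$. Three difficulties remain.

- **The shock has strength $\sqrt t$, and its boundary condition is not dissipative.** We add to the usual energy the energy of a derivative along the sound rays, and the sum has a coercive flux. Combining energies of derivatives in this way goes back to Blokhin [5]. The resulting estimate is a singular-weight counterpart of the one in [18].
- **Light rays graze the shock.** We therefore have no top-order trace estimate for $\partial g$. We use Alinhac's good unknown [4] for the fluid, but not for the gravitational field near the shock. The jump conditions need only the trace of $g$.
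- **The sound cone behind the shock is a free surface.** On a fixed background it bounds the prior solution and is known. Here gravitational waves perturb the fluid on both sides of it, and locating it seems to lose a derivative, as for the sonic waves of [19]. We count one normal derivative as two tangential ones, as is usual for characteristic boundaries, and cancel the loss by a second correction to the good unknown.

### 1.3 Paper Outline

Section 2 reduces (1.1) to a first-order problem. Section 3 defines the function classes and restates the theorem for that problem. Section 4 constructs approximate solutions. Sections 5–7 contain the linear estimate, local existence and the higher-order estimates. Section 8 completes the proof, and Section 9 gives examples.

## 2. The Einstein–Euler Equations and Their First-Order Formulation

### 2.1 Notations

We write $X=(t,x,y)$. Greek indices refer to these coordinates, with $0$ standing for $t$, and $a,b\in\{1,2\}$ refer to $y$. A star denotes the value on $\Gamma$, which is a function of $y$. Traces from the left and right of the shock are $f_l,f_r$, and $[f]=f_l-f_r$. We put $\mu=3u^2-t$.

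### 2.2 The Fluid Equations

Let $U^f\in\mathbb R^5$ consist of $p$, $s$ and three parameters for $v$. The conservation laws have fluxes $F^\alpha(X,g,U^f)$. There is an invertible matrix $S(X,g,U^f)$ such that $A_f^\alpha=S\,\partial F^\alpha/\partial U^f$ is the symmetric matrix of the form
$$v^\alpha\Big(\frac{\dot p^2}{(\varrho+p)c^2}+(\varrho+p)g(\dot v,\dot v)+\dot s^2\Big)+2\dot p\,\dot v^\alpha,\qquad \dot v\perp v.\tag{2.1}$$
Relative to the form in parentheses, $A_f(\xi)=\xi_\alpha A_f^\alpha$ has the triple eigenvalue $\xi(v)$ and the acoustic eigenvalues $\xi(v)\pm c|\xi^\perp|$. Here $\xi^\perp$ is the part of $\xi$ orthogonal to $v$.

In the coordinates $(t,u,y)$, the equations say that $(A_f^x+uA_f^0)\partial_uU^f$ is $\mu$ times a smooth function. On $\Gamma$ we have $\mu=\mu_u=0$ and $\partial_ug=\mu\,\partial_xg=0$. Hence $r=\partial_uU^f|_\Gamma$ lies in $\ker A^x_{f*}$. Differentiating in $u$ and pairing with $r$ gives
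$$(\mathrm dA_f^x\cdot r)(r,r)=-A_f^0(r,r).$$
So $r$ belongs to a speed that vanishes on $\Gamma$ and has derivative $-1$ along $r$. The triple speed is linearly degenerate, so this speed is acoustic, and $r$ has $\dot p\neq0$. After replacing $(x,u)$ by $(-x,-u)$ if necessary, it is the faster acoustic speed.

Rescale $S$ so that $A^0_{f*}(r,r)=1$. Replace $y^a$ by $y^a-tA^a_{f*}(r,r)$, so that $A^a_{f*}(r,r)=0$. Then $\partial_t=A^\alpha_{f*}(r,r)\partial_\alpha$ on $\Gamma$. This vector is timelike, because $c<1$.

### 2.3 The Gravitational Equations

Let $\mathcal H_\nu$ be the contracted Christoffel symbols in the wave coordinates. The reduced Einstein equations are
$$\mathrm{Ric}_{\alpha\beta}-\nabla_{(\alpha}\mathcal H_{\beta)}=\kappa(\mathbf T_{\alpha\beta}-\tfrac12g_{\alpha\beta}\operatorname{tr}\mathbf T).\tag{2.2}$$
For each metric component they have the form $g^{\alpha\beta}\partial_\alpha\partial_\beta g=\mathcal F(X,g,\partial g,U^f)$.

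Fix a small constant $\lambda_5>0$ such that $N=\partial_t+\lambda_5\partial_x$ is timelike. Introduce $K_\alpha$ in place of $\partial_\alpha g$, here and in the fluid equations, and consider
$$Ng=N^\alpha K_\alpha,\qquad g^{\beta\gamma}N^\alpha(\partial_\alpha K_\gamma-\partial_\gamma K_\alpha)=N^\beta(g^{\alpha\gamma}\partial_\alpha K_\gamma-\mathcal F).\tag{2.3}$$
This is a symmetric hyperbolic system for $U^h=(g,K)$, with principal part depending only on $(X,g)$. Its speeds are the two light speeds and $\lambda_5$. Contracting the second equation with $N_\beta$ shows that both of its sides vanish. Consequently
$$N(K_\alpha-\partial_\alpha g)=0.\tag{2.4}$$

### 2.4 The Reduced Problem

Put $U=(U^f,U^h)$ and $A^\alpha=\operatorname{diag}(A_f^\alpha,A_h^\alpha)$. We look for $U$ and a front $x=\phi(t,y)$ such that
$$A^\alpha\partial_\alpha U+C(X,U)=0\ \text{ off the front},\qquad [U^h]=0,\qquad \mathcal B:=[F^x-\phi_tF^0-\phi_aF^a]=0.\tag{P}$$

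Write $\mathsf A^\alpha=(A^0)^{-1}A^\alpha$ and $\mathsf C=(A^0)^{-1}C$. Near $\Gamma$, and for small $q$,
$$\mathsf A^x-q_a\mathsf A^a=\sum_{j=1}^6\lambda_j\Pi_j,\qquad \lambda_1<\dots<\lambda_6,$$
with smooth eigenvalues and projections. In order, they belong to light, slow sound, the flow, fast sound, $N$, and light.

Subtract $U_*(y)$ from $U$. Take $e_1=r$ as the first fluid basis vector, and choose the other four $A^0_{f*}$-orthogonal to it. Write $U=(w,U')$, and let $\mathcal U(t,u,y)$ be the given solution. Then
$$\mathcal U=ue_1+O(|t|+u^2),\qquad \lambda_4^*=0,\qquad \partial_w\lambda_4^*=-1,\qquad \partial_u\mathcal U^h=O(\mu).\tag{2.5}$$
The last statement follows from (2.3), because $A^x_{h*}$ is invertible. Moreover
$$A^0_{f*}e_1=e_1,\qquad A^x_{f*}=\operatorname{diag}(0,-\Lambda),\qquad A^a_{f*}e_1=(0,B^a),\qquad \Lambda>0,\tag{2.6}$$
and
$$Q(\eta):=\langle\Lambda^{-1}B^a\eta_a,B^b\eta_b\rangle\gtrsim|\eta|^2.\tag{2.7}$$
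Indeed, $A_f(\xi)r=0$ implies $(\varrho+p)\xi(v)\dot v+\dot p\,\xi^\perp=0$. The solutions $\xi$ of this equation form a line, which is spanned by $\mathrm dx$. So $B^a\eta_a\neq0$ for $\eta\ne0$.

**Jump conditions.** Write $[F^\alpha]=\bar F^\alpha[U^f]$, where $\bar F^\alpha$ is the Jacobian averaged over the segment between the two states, evaluated at the mean value of $g$. The pencil $\bar F^x-\phi_a\bar F^a-\mathfrak s\bar F^0$ has a simple root $\mathfrak s$ near $0$, with kernel spanned by $(1,\mathfrak r)$. Extend $\mathfrak r$ by zero in the $U^h$ components. For a weak shock of the fourth family, the jump conditions in (P) are then equivalent to
$$\phi_t=\mathfrak s,\qquad [U']=[w]\,\mathfrak r.\tag{2.8}$$
Both $\mathfrak s$ and $\mathfrak r$ are smooth and symmetric in $(U_l,U_r)$. On the diagonal $\mathfrak s=\lambda_4$, and $\mathfrak r_*=0$.

**Localization.** Sections 3–7 use nothing about $C$ except its smoothness. We may therefore assume $y\in\mathbb T^2$. Indeed, if $y$ ranges over a disc, pull back the coefficients and $\mathcal U$ by a smooth map from $\mathbb T^2$ into the disc that is the identity near the chosen point. The resulting error is a smooth function of $(t,u,y)$. By (2.5) it is a smooth function of $(t,w,y)$, so we may subtract it from $C$.

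Similarly, we cut off the solution and freeze the coefficients for $|x|$ bounded away from zero, and absorb the error into $C$. Thus $x\in\mathbb R$, and $U=0$ is a solution for large $|x|$. Neither change affects the equations near the part of $\Gamma$ under consideration.

## 3. Reference Solutions, Function Classes and Statement of the Main Result

### 3.1 Reference Solutions

Extend $\mathcal U$ smoothly to $t>0$. Let $u^+$ and $u^-$ be the largest and smallest roots of $u^3-tu=x$. On $\pm x\ge-t^{3/2}/4$, the root $u^\pm$ is smooth and $\mu\approx(t^{3/2}+|x|)^{2/3}$.

**Lemma 3.1 (Two overlapping solutions).** *For small $T$, the differential equations in (P) have smooth solutions $U^\pm$ on $\{0<t\le T,\ \pm x\ge-t^{3/2}/8\}$. For small $|x|$,
$$U^\pm=\mathcal U(t,u^\pm,y)+R^\pm,$$
where $R^\pm$ is smooth on $[0,T]\times\mathbb R\times\mathbb T^2$ and vanishes to infinite order at $t=0$.*

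*Proof.* We construct $U^+$. Join the two branches in the strip $-\frac14\le x/t^{3/2}\le-\frac18$, using a cutoff in $x/t^{3/2}$. The resulting function $\tilde U$ satisfies $|\partial\tilde U|\lesssim1/t$, and its higher derivatives grow at most like powers of $1/t$.

Let $P(U)=\mathsf A^\alpha\partial_\alpha U+\mathsf C$. Let $f$ be the error of the branch $u^+$, multiplied by the same cutoff. All derivatives of $f$ are $O(t^\infty)$. Solve
$$P(\tilde U+R)=P(\tilde U)-f,$$
first with $f$ cut off to $t\ge\delta$ and $R=0$ for earlier times. While $\|R\|_{W^{1,\infty}}$ is small, the energy method and Moser's inequalities give
$$\tfrac{d}{dt}\|R\|_{H^k}\le C_kt^{-1}\|R\|_{H^k}+C_kt^{-C_k}\|R\|_{H^{k-1}}+C_k\|f\|_{H^k}.$$
Here the norms are defined using $A^0$, and the middle term is absent for $k=0$. By induction, $\|R\|_{H^k}=O(t^\infty)$ uniformly in $\delta$. The case $k=3$ gives a uniform time of existence. Now let $\delta\to0$. ∎

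**Lemma 3.2 (Characteristic surfaces).** *For $j\le3$ the solution $U^-$, and for $j\ge5$ the solution $U^+$, has a $\lambda_j$-characteristic surface $x=t(\lambda_j^*+\vartheta_j^0)$. The function $\vartheta_j^0$ is smooth in $(t^{1/3},y)$ and vanishes at $t=0$.*

*Proof.* The solutions $U^\pm$ are restrictions of smooth functions of $(t,u,y)$. Seek the surface as a graph $t=\tau(u,y)$ with $\tau(0,y)=0$ and $\tau_u=k\mu$. Since $\mu\,\mathrm du=\mathrm dx+u\,\mathrm dt$, it is characteristic when
$$k^{-1}-u=\lambda_j\big|_{q=-\nabla_y\tau/k}.$$
This determines $k$ smoothly near $1/\lambda_j^*$. So $\tau$ solves a regular Hamilton–Jacobi equation, and $\tau=u^3/\lambda_j^*+O(u^4)$. Inverting this relation proves the lemma. ∎

We put $\vartheta_4^0=0$.

### 3.2 Coordinates and Function Classes

Let $z_j=j-4$, and fix a small $\iota>0$. Choose smooth functions $\Theta^0(z,y)$, $\chi(z)$ and $\chi_j(z)$ as follows:

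- $\partial_z\Theta^0>0$, and $\Theta^0=\lambda_j^*+z-z_j$ for $|z-z_j|\le4\iota$;
- $\chi=\pm(z-z_j)$ on these intervals, and $\chi$ has no other zeros;
- $\chi_j=1$ on $I_j=\{|z-z_j|\le2\iota\}$, and $\chi_j$ is supported in $|z-z_j|<3\iota$.

We use coordinates $(t,z,y)$ with $x=\Phi=t\Theta(t,z,y)$ and $z$ in a bounded interval. The shock is $z=0$. Put
$$J=\Theta_z,\qquad Y=U_z/J=t\,\partial_xU,\qquad \ell_j=\lambda_j-\Phi_t,$$
where $\lambda_j$ and $\Pi_j$ are evaluated at $q=\nabla_y\Phi$. Put also
$$d=\sqrt t+|z|,\qquad\rho=(td)^{1/3}.$$
For a parameter $\delta\ge0$ and $t>\delta/2$, define
$$Z_0=t\partial_t,\qquad Z_a=\partial_{y^a},\qquad Z_3=\chi\partial_z,\qquad Z_4=\Big(\chi_4d+\frac\delta t\sum_{j\ne4}\chi_j\Big)\partial_z.$$
The equations become $\mathbb LU+tC=0$, where
$$\mathbb L=A^0Z_0+tA^aZ_a+J^{-1}A^z\partial_z,\qquad A^z=A^x-\Phi_tA^0-\Phi_aA^a=A^0\sum_j\ell_j\Pi_j.\tag{3.1}$$
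We abbreviate $\mathsf Z=Z_0+t\mathsf A^aZ_a$.

For a weight $m$, write $f\in\mathcal O(m)$ if $f$ and all its iterated derivatives by $Z_0,\dots,Z_4$ are $O(m)$ on each side of $z=0$, uniformly in $\delta$. Write $f\in\mathcal L(m)$ if, in addition, $f$ is Lipschitz in $z$ on each side and $d\,\partial_zf\in\mathcal O(m)$.

On $I_j$, $j\neq4$, we will use the following fact:
$$a\in\mathcal L(t^k),\quad a|_{z_j}=0,\quad f\in\mathcal L(t^l)\quad\Longrightarrow\quad a/\chi\in\mathcal O(t^k),\quad a\,\partial_zf\in\mathcal L(t^{k+l}).\tag{3.2}$$
To see this, write $a/\chi$ as an average of $a_z$, and note that $\partial_z(af_z)=a_zf_z+(a/\chi)Z_3f_z$.

### 3.3 Statement of the Main Result

**Definition 3.3 (Configurations and regular developments).** A *configuration* consists of a function $V(t,z,y)$ supported in $z_1\le z\le z_6$, and functions $\vartheta_j(t,y)$ with $\vartheta_1=\vartheta_1^0$ and $\vartheta_6=\vartheta_6^0$. It defines
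$$\Theta=\Theta^0+\sum_j\chi_j\vartheta_j,\qquad U=U^\pm(t,\Phi,y)+V\quad(\pm z>0).$$
It is *admissible* if $V\in\mathcal L(t)$ and $\vartheta_j-\vartheta_j^0\in\mathcal O(t)$.

A *regular development* is an admissible configuration, with $\delta=0$, that solves (P) and for which each surface $z=z_j$, $j\ne4$, is $\lambda_j$-characteristic.

Outside the two light cones, a regular development is thus the classical solution $U^\pm$.

The roots $u^\pm$ are weighted homogeneous in $(t,x)$, and $t^{3/2}+|\Phi|\approx\rho^3$. Together with (2.5), this shows that for small $t$ every admissible configuration satisfies
$$U\in\mathcal O(\rho),\qquad Y\in\mathcal O(\rho/d),\qquad Z_0U^h=O(t),\qquad -\operatorname{sgn}(z)\,\ell_4\approx d.\tag{3.3}$$
Note that $\rho\lesssim d$. On the shock,
$$U_l=-\sqrt t\,e_1+O(t),\qquad U_r=\sqrt t\,e_1+O(t),\qquad \phi_t=O(t).\tag{3.4}$$

**Theorem 3.4 (Existence and uniqueness for the reduced problem).** *Problem (P) has a regular development. Any two regular developments agree for small $t$.*

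## 4. Construction of Approximate Solutions

We measure the error of a configuration by the collection $\mathsf E=(E_j,\mathsf e_j,b)$, where
$$\mathsf e_j=\ell_j|_{z=z_j}\ \ (j\ne4),\qquad \mathsf e_4=\mathfrak s-\phi_t,\qquad b=[U']-[w]\mathfrak r,$$
$$E_j=\Pi_j^*\Pi_j\big(\mathsf ZU+t\mathsf C+\tilde\ell_jY\big).$$
Here $\tilde\ell_4=\ell_4$, and $\tilde\ell_j=\ell_j-\chi_j\mathsf e_j$ for $j\ne4$. This modification makes $\tilde\ell_j$ vanish at $z_j$ for every configuration. The defects $\mathsf e_1,\mathsf e_6$ always vanish. An admissible configuration with $\delta=0$ is a regular development exactly when $\mathsf E=0$.

An increment $(W,\psi_2,\dots,\psi_5)$ of $(V,\vartheta_2,\dots,\vartheta_5)$, with $W=(w,W')$, belongs to $\mathfrak X^k$ if
$$w\in\mathcal L(t^k),\qquad W'\in\mathcal L(t^{k+1/6}),\qquad\psi_j\in\mathcal O(t^k).$$
An error belongs to $\mathfrak Y^k$ if $E_4,\mathsf e_j\in\mathcal O(t^k)$ and $b\in\mathcal O(t^{k+1/6})$, and if for $j\neq4$
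$$E_j\in\mathcal O(t^{k+1/6}d^{-2/3}),\qquad E_j\in\mathcal L(t^{k+1/6})\ \text{ on }I_j.$$
All functions of $z$ here are supported in $[z_1,z_6]$.

Let $\mathbf c^0$ be the configuration $V=0$, $\vartheta_j=\vartheta_j^0$. Let $a_4$ be the value of $\ell_4/J$ at $\mathbf c^0$, and put $a_j=(\lambda_j^*-\Theta^0)/\Theta^0_z$ for $j\ne4$.

**Lemma 4.1 (The model operator).** *There is $c_4\in\mathcal O(\rho/d)$ with the following property. Define $\mathsf M(W,\psi)$ by*
$$E_4=(Z_0+a_4\partial_z+c_4)w\,e_1,\qquad E_j=(Z_0+a_j\partial_z)\Pi_j^*W,\qquad b=[W'],$$
$$\mathsf e_4=-(Z_0+\tfrac32)\psi_4-\tfrac12(w_l+w_r),\qquad \mathsf e_j=-(Z_0+1)\psi_j+\partial_w\lambda_j^*\,w|_{z_j}.$$
*If $\mathbf c$ and $\mathbf c+\dot{\mathbf c}$ are admissible and $\dot{\mathbf c}\in\mathfrak X^k$ with $k\ge5/6$, then*
$$\mathsf E(\mathbf c+\dot{\mathbf c})-\mathsf E(\mathbf c)-\mathsf M\dot{\mathbf c}\in\mathfrak Y^{k+1/6}.$$

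*Proof.* Subtracting the equation for $U^\pm$ gives
$$E_j=\Pi_j^*\Pi_j\big(\mathsf ZV+J^{-1}\tilde\ell_jV_z+\mathsf DV-(\ell_j-\tilde\ell_j)\,t\partial_xU^\pm\big).$$
The matrix $\mathsf D\in\mathcal O(\rho/d)$ is a combination of $t$, $t\partial_xU^\pm$ and $t\nabla_yU^\pm$, with coefficients smooth in $(X,U^\pm,V)$.

The increment changes $\mathsf D$ by $\mathcal O(t^k\rho/d^2)$, and the other coefficients by $\mathcal O(t^k)$. Since $V\in\mathcal L(t)$, these changes contribute $\mathcal O(t^{k+1}/d)\subset\mathcal O(t^{k+1/2})$. Freezing the coefficients of $W$ at $\mathbf c^0$ makes an error of the same size. The last term is supported where $d\approx1$, and it changes by $\mathcal O(t^{k+1/3})$.

At $\mathbf c^0$ we have $\Pi_j-\Pi_j^*\in\mathcal O(\rho)$, and $\ell_j/J-a_j\in\mathcal O(\rho)$ for $j\neq4$. For $j\ne4$, the remainder is therefore $\mathcal O(t^k\rho/d)=\mathcal O(t^{k+1/3}d^{-2/3})$. On $I_j$ every coefficient of $\partial_z$ vanishes at $z_j$, so (3.2) gives the Lipschitz bound.

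For $j=4$, take $c_4=\mathsf D_{11}$ at $\mathbf c^0$. The remainder is $\mathcal O(\rho t^k)+\mathcal O(t^{k+1/6})$.

On the shock, $t\partial_xU^\pm=\frac12e_1+\mathcal O(\sqrt t)$. So the traces of $U$ change by $W+\frac12\psi_4e_1+\mathcal O(t^{k+1/2})$. There $\partial\mathfrak s/\partial w_{l,r}=-\frac12+\mathcal O(\sqrt t)$, and $[w],\mathfrak r\in\mathcal O(\sqrt t)$. This gives the formulas for $\mathsf e_4$ and $b$. The formula for $\mathsf e_j$ follows from $t\partial_xU^\pm\in\mathcal O(t^{1/3})$ at $z_j$. ∎

**Lemma 4.2 (Transport estimates).** *Let $k\ge1$. If $\delta>0$ and $\mathsf f\in\mathfrak Y^k$ vanishes for $t\le2\delta/3$, then $\mathsf M\dot{\mathbf c}=\mathsf f$ has a solution in $\mathfrak X^k$ that vanishes there. If $\delta=0$, $\dot{\mathbf c}\in\mathfrak X^{5/6}$ and $\mathsf M\dot{\mathbf c}\in\mathfrak Y^k$, then $\dot{\mathbf c}\in\mathfrak X^k$.*

*Proof.* We integrate along characteristics, using $\sigma=\log t$ as time. No forward characteristic leaves $[z_1,z_6]$.

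The characteristics for $w$ run into $z=0$ from both sides, so no boundary condition is needed. On $I_4$ we have $a_4=-z+\mathcal O(\rho)$. Commute the equation with $Z_0,Z_1,Z_2$, and eliminate $\partial_zw$ using the equation. All new coefficients are $O(\rho/d)$ on $I_4$ and bounded elsewhere.

These coefficients are integrable along characteristics, uniformly. Indeed, the complement of $I_4$ is crossed in bounded time, and $\zeta=|z|/\sqrt t$ satisfies
$$-\frac{d\zeta}{d\sigma}\gtrsim1+\zeta,\qquad \frac\rho d=(1+\zeta)^{-2/3}.$$
Grönwall's inequality bounds all these derivatives of $w$ by $O(t^k)$. Since $|a_4|\approx d$, the equation then bounds $d\,\partial_zw$ and, inductively, the derivatives involving $Z_3$ and $Z_4$.

For $j\ne4$, a characteristic crosses $z=0$ at most once, with speed bounded below, and the jump there is prescribed by $b$. It spends bounded time outside $I_j$, and $d^{-2/3}$ is integrable across $z=0$. On $I_j$ the operator is $Z_0-(z-z_j)\partial_z$, which commutes with $Z_0,\dots,Z_4$ and with $t^{-1}\partial_z$. The same argument gives $\Pi_j^*W\in\mathcal O(t^{k+1/6})$. Applied to $t^{-1}\partial_z\Pi_j^*W$ on $I_j$, it gives the Lipschitz bound, because $k+\frac16>1$.

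Finally, the equations for $\psi_j$ are integrated directly in $t$. ∎

**Proposition 4.3 (Approximate solutions).** *There is $T>0$ such that, for each small $\delta>0$, there is a configuration $(U^{\rm app},\Theta^{\rm app})$ on $\delta\le t\le T$ with the following properties. It is smooth on each side of the shock and satisfies the jump conditions exactly. It is admissible and its error lies in every $\mathfrak Y^k$, with bounds independent of $\delta$.*

*Proof.* At $\mathbf c^0$, only $\mathsf e_4$ and $b$ are nonzero. The two traces are $\mathcal U(t,\pm\sqrt t,y)+O(t^\infty)$. Their mean is $\mathcal O(t)$, and $[U']\in\mathcal O(t^{3/2})$. By symmetry $\mathfrak s,\mathfrak r\in\mathcal O(t)$. Hence $\mathsf E(\mathbf c^0)\in\mathfrak Y^1$.

Let $\beta$ be a smooth function with $\beta=0$ on $(-\infty,2/3]$ and $\beta=1$ on $[1,\infty)$. Consider the residual
$$\mathsf E(\mathbf c)-(1-\beta(t/\delta))\,\mathsf E(\mathbf c^0).$$
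If it lies in $\mathfrak Y^k$, Lemmas 4.1 and 4.2 give a correction in $\mathfrak X^k$ that puts it in $\mathfrak Y^{k+1/6}$. All corrections vanish for $t\le2\delta/3$.

Sum the corrections asymptotically, multiplying the $m$-th by a cutoff to $t\le\tau_m$, with $\tau_m\to0$ rapidly. The $\tau_m$ can be chosen independently of $\delta$. By Lemma 4.1, the residual of the sum lies in every $\mathfrak Y^k$.

Finally, the derivative of $(\mathsf e_4,b)$ with respect to $U_l$ is uniformly invertible. So for $t\ge\delta$ we can enforce (2.8) exactly by adding, on the left, $\chi_4$ times a function of $(t,y)$ in $\mathcal O(t^\infty)$. ∎

Because of $Z_4$, *all* derivatives of the error are $O(\delta^\infty)$ on $\delta\le t\le2\delta$.

## 5. Bootstrap Assumptions and the Basic Energy Estimate

### 5.1 Bootstrap Assumptions

Let $U$ be a piecewise smooth solution of (P) on $\delta\le t\le T'\le T$, with front $\phi$, that equals $U^\pm$ outside the light cones. We express it in the coordinates
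$$\Theta=\Theta^{\rm app}+\Psi,\qquad \Psi=\chi_4\psi+\Xi,\qquad t\psi=\phi-\phi^{\rm app}.$$
Here $\Xi$ solves the following Hamilton–Jacobi equation, in which $z$ is a parameter:
$$(Z_0+1)\Xi=\sum_{j\ne4}\chi_j\big(\lambda_j-\lambda_j^{\rm app}+\mathsf e_j^{\rm app}\big),\qquad\Xi|_{t=\delta}=0.\tag{5.1}$$
This choice and (3.2) give
$$\ell_j=\tilde\ell_j^{\rm app}=k_j\chi\quad\text{on }I_j\ (j\neq4),\qquad k_j\in\mathcal O(1).\tag{5.2}$$
Put $W=U-U^{\rm app}$, as functions of $(t,z,y)$. Both $W$ and $\Xi$ are supported in $[z_1,z_6]$.

From now on $Z^\alpha$ is a product of the commuting fields $Z_0,\dots,Z_3$, and $Z^{\le n}$ collects the products of length at most $n$. Let $\mathbf j$ consist of $U$, $\Theta$ and their first derivatives by $Z_0,Z_1,Z_2,\partial_z$. Put $\dot{\mathbf j}=\mathbf j-\mathbf j^{\rm app}$. The bootstrap assumption is
$$|Z^{\le12}\dot{\mathbf j}|\le t^{10}.\tag{B}$$
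Under (B), the bounds (3.3) and (3.4) hold for $U$ up to twelve derivatives.

The expression $\mathcal P=J(\mathbb LU+tC)$ is a smooth function of $(t,y,\mathbf j)$. A variation $(\dot U,\dot\Theta)$ changes $U$ at fixed $x$ by $G=\dot U-\dot\Theta Y$. Since $\mathcal P=0$ and $|t\partial_XU|\lesssim1$, we obtain Alinhac's identity
$$\mathrm d\mathcal P(\dot U,\dot\Theta)=J\mathbb LG+O(|G|).\tag{5.3}$$

### 5.2 The Linear Estimate

Put $D=(Z_0,t^{5/4}Z_1,t^{5/4}Z_2)$, and
$$\|f\|_\gamma^2=\int_\delta^{T'}\!\!\!\iint t^{-2\gamma-1/2}|f|^2\,dz\,dy\,\frac{dt}t,\qquad \|f\|_{\gamma,\partial}^2=\int_\delta^{T'}\!\!\!\int t^{-2\gamma}\big|f|_{z=0}\big|^2\,dy\,\frac{dt}t.$$
Boundary norms include both traces. Since $\int\rho^2d^{-2}dz\lesssim\sqrt t$, we have
$$\|\psi Y\|_\gamma\lesssim\|\psi\|_{\gamma,\partial}.\tag{5.4}$$

**Proposition 5.1 (Basic energy estimate).** *Assume (B), with $T$ small. Let $G$ be supported in $[z_1,z_6]$, Lipschitz on each side of $z=0$ and smooth near $z=0$ on each side. Let $\psi(t,y)$ be smooth, and suppose that $G$ and $\psi$ vanish at $t=\delta$. On $z=0$ put $\dot U=G+\psi Y$, and assume $[\dot U^h]=0$. Then for $\gamma\ge\gamma_0$,*
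$$\gamma^{1/2}\|G\|_\gamma+\|(\dot U^f,\dot g,D\psi,\gamma\psi)\|_{\gamma,\partial}\lesssim\|\mathbb LG\|_\gamma+\|t^{-1/2}\mathrm d\mathcal B(\dot U,\psi)\|_{\gamma,\partial}.$$
*Here the variation of the front is $t\psi$. The constant, $T$ and $\gamma_0$ are independent of $\delta$, $T'$ and $\gamma$.*

*Proof.* Conjugate by $t^\gamma$ and keep the same letters, so that the weights disappear. Put $\epsilon=\sqrt t$, $\sigma=\log t$ and $\zeta=z/\epsilon$. The bulk measure becomes $d\zeta\,dy\,d\sigma$, and $D$ becomes $(D_0,D_y)$ with $D_0=\partial_\sigma+\gamma$. Functions vanishing initially satisfy $\|D_0f\|\ge\gamma\|f\|$. By (3.3), the coefficients of $J\mathbb L$ have bounded divergence.

**Step 1: the gravitational field.** The function $\tilde G=G^h+\chi_4\psi Y^h$ is continuous across the shock, and so is $A_h^z$. On the support of $\chi_4$ the matrix $A_h^z$ is uniformly invertible. The equation and (3.3) therefore give $Y^h=O(t)$. Differentiating the equation for $U^h$ in $x$ gives $\mathbb LY^h=O(t)$. Hence
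$$\|\mathbb L\tilde G\|\lesssim\|\mathbb LG\|+\|D\psi\|_\partial.$$
The energy identity for $\tilde G$ has no boundary term. Its $g$ component solves a transport equation along $N$, which crosses the shock from left to right. The energy identity for that component on $z<0$ controls its trace. Thus
$$\gamma\|\tilde G\|+\gamma^{1/2}\|\dot g\|_\partial\lesssim\|\mathbb LG\|+\|D\psi\|_\partial.\tag{5.5}$$

**Step 2: rescaling the fluid.** From here on all matrices refer to the fluid block. Put $\Sigma=\operatorname{diag}(1,\sqrt\epsilon\,I_4)$ and $\hat G=\Sigma^{-1}G^f$. By (2.5), (2.6) and (3.4), on the shock
$$\epsilon^{-1}\Sigma A^z\Sigma=\operatorname{diag}(\pm1,-\Lambda)+O(\sqrt\epsilon),$$
with the upper sign on the left. On the right this matrix is negative definite. The energy identity on $z>0$ gives
$$\gamma^{1/2}\|G^f\|_{z>0}+\|\hat G_r\|_\partial\lesssim\|\mathbb LG\|.\tag{5.6}$$

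In the layer $-2\le\zeta\le0$ we have
$$\Sigma\mathbb L\Sigma=\hat A^\zeta\partial_\zeta+\hat A^0D_0+\hat A^aD_a+O(1)=:\hat A^\zeta(\partial_\zeta-\mathcal G)+O(1).$$
Up to errors $O(\sqrt\epsilon)$, the matrices are
$$\hat A^0=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad \hat A^a=\begin{pmatrix}0&(B^a)^{\mathsf T}\\B^a&0\end{pmatrix},\qquad \hat A^\zeta=\begin{pmatrix}e(\zeta)&0\\0&-\Lambda\end{pmatrix}.$$
Here $e(\zeta)=-u^-|_{t=1,x=\zeta}-\frac32\zeta\ge1$, and $e(0)=1$. The coefficients of $\mathcal G$ have bounded first derivatives in $(\sigma,\zeta)$ and bounded derivatives in $y$ up to order four.

Write $B=B^aD_a$. At $\zeta=0$ we have $\mathcal G=\mathcal G_*+O(\sqrt\epsilon)D$, where
$$D_0+\mathcal G_*=\begin{pmatrix}0&-(B^a)^{\mathsf T}D_a\\ \Lambda^{-1}B&D_0\end{pmatrix}.\tag{5.7}$$

**Step 3: the boundary condition.** On the shock, $A^zY=-(A^0Z_0U+tA^aZ_aU+tC)=O(\epsilon)$. Therefore
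$$\mathrm d\mathcal B=[S^{-1}A^zG^f]-[F^0]D_0\psi-t[F^a]Z_a\psi+O(\epsilon)(|\psi|+|\dot g|).$$
By (3.4), $S_l[F^\alpha]=-2\epsilon A_*^\alpha e_1+O(\epsilon^2)$. Multiply the last display by $\epsilon^{-1}\Sigma S_l$, and put $\psi'=-2\psi$. Using (5.5) and (5.6), we find
$$\hat G_l=(D_0\psi',-\Lambda^{-1}B\psi')+R,\qquad\|R\|_\partial\lesssim\mathcal R,\tag{5.8}$$
where
$$\mathcal R=\|t^{-1/2}\mathrm d\mathcal B\|_\partial+\|\mathbb LG\|+(T^{1/4}+\gamma^{-1/2})\|D\psi\|_\partial.$$

**Step 4: two energies.** Let $m=e^{M\max(\zeta,-2)}$, and let $\|\cdot\|_m$ be the norm on $z<0$ with this weight. For $H=\Sigma\hat H$ vanishing initially, define the flux
$$\mathfrak F(H)=\int_{\zeta=0}\langle\hat A^\zeta\hat H,\hat H\rangle.$$
In the layer, $-\langle\hat A^\zeta\hat H,\hat H\rangle\ge c_0|\hat H|^2-C|H|^2$. So, for $\gamma$ large depending on $M$, the weighted energy identity gives
$$\mathfrak F(H)+c_0\gamma\|H\|_m^2+c_0M\|\hat H\|^2_{m,\rm layer}\le C\int m\,|\langle\mathbb LH,H\rangle|.\tag{5.9}$$

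We apply this to $G^f$ and to a second function. For a small constant $\nu>0$, put $\mathcal N=\nu D_0+|D_y|$, and let $\mathcal N^{-1}$ be its inverse with zero initial data. For $f$ vanishing initially, the cross term in $\|\mathcal Nf\|^2$ is nonnegative. Hence
$$\nu^2\|D_0f\|^2+\|D_yf\|^2\le\|\mathcal Nf\|^2.\tag{5.10}$$
So $\mathcal T=(D_0+\mathcal G)\mathcal N^{-1}$ is bounded on $L^2(d\sigma\,dy)$, uniformly in $\gamma$ and $\zeta$.

The commutators $[\partial_\zeta-\mathcal G,D_0+\mathcal G]=\partial_\zeta\mathcal G+[D_0,\mathcal G]$ and $[\mathcal N,\mathcal G]$ are bounded operators composed with $D$. Here we use that the commutator of $|\nabla_y|$ with a $C^4$ function is bounded, as one sees by Fourier series. It follows that, for $f$ vanishing initially,
$$\|(\partial_\zeta-\mathcal G)\mathcal Tf\|\le C_\nu\big(\|(\partial_\zeta-\mathcal G)f\|+\|f\|\big).$$

Take $\hat H=\mathcal T(\tilde\chi\hat G)$, where $\tilde\chi(\zeta)$ is supported in the layer and equals $1$ near $0$. This function vanishes initially. By (5.9),
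$$\mathfrak F(H)\le C_\nu\big(\|\hat G\|^2_{m,\rm layer}+\|\mathbb LG\|^2\big),\tag{5.11}$$
with $C_\nu$ independent of $M$.

**Step 5: coercivity of the flux.** Put $\varphi=\mathcal N^{-1}\psi'$. Apply the matrix (5.7) to $(D_0\varphi,-\Lambda^{-1}B\varphi)$. The second component cancels up to first-order terms. So (5.8) and (5.10) give
$$\hat H|_{\zeta=0}=(Q(D_y)\varphi,0)+O_{L^2}(C_\nu\mathcal R).$$
By (2.7), $Q(D_y)$ is elliptic. Hence, up to errors $C_\nu\mathcal R(\mathcal R+\|D\psi\|_\partial)$,
$$\mathfrak F(H)\ge c_0\||D_y|^2\varphi\|_\partial^2,\qquad \mathfrak F(G^f)\ge\|D_0\psi'\|_\partial^2-C\|D_y\psi'\|_\partial^2.$$
We have $\mathcal ND_0\varphi=D_0\psi'-\frac54|D_y|\varphi$. Applying (5.10) to $D_0\varphi$ therefore gives
$$\|D_y\psi'\|_\partial\le\||D_y|^2\varphi\|_\partial+\nu\|D_0\psi'\|_\partial+2\nu\|\psi'\|_\partial.$$
Choose $\nu$ small and then $M_1$ large. We obtain
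$$\mathfrak F(G^f)+M_1\mathfrak F(H)\ge c_0\|D\psi\|_\partial^2-C\mathcal R^2.$$

Add $M_1$ times (5.11) to (5.9) for $G^f$. Choose $M$ large to absorb the layer term. Then choose $T$ small and $\gamma$ large to absorb the last term of $\mathcal R$. Together with (5.5), (5.6) and (5.8), this proves the proposition. ∎

**Lemma 5.2 (Uniform stability of the fluid shock).** *For small $t>0$, a fluid shock satisfying (3.4) with $\nabla_y\phi=O(t^2)$ obeys the uniform Lopatinskii condition, when $g$ is frozen.*

*Proof.* Freeze the rescaled coefficients, and replace $D$ by $(\tau,i\eta)$, with $\operatorname{Re}\tau>0$ and $|(\tau,\eta)|=1$. By the energy identity there are no decaying modes on the right. The decaying modes on the left form a $\mathcal G$-invariant subspace on which the flux is nonpositive.

Let $\hat G=(\tau\psi',-i\Lambda^{-1}B^a\eta_a\psi')+R$ lie in this subspace. Apply the flux inequality to $(\tau+\mathcal G)\hat G$ and to $\hat G$. This bounds $Q(\eta)^2|\psi'|^2$ and $(|\tau|^2-Q(\eta))|\psi'|^2$ from above by
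$$C(|R|+t^{1/4}|\psi'|)(|R|+|\psi'|).$$
Hence $|\psi'|+|\hat G|\lesssim|R|$. As in Step 3, $|R|$ is bounded by the rescaled boundary datum plus $Ct^{1/4}|\psi'|$, and the last term is absorbed. ∎

## 6. Local Existence of Shock Fronts

We use two published results.

**Majda's linear theorem** ([17]; see also [20]). Consider linear symmetric hyperbolic systems with smooth coefficients and constant multiplicities on the two sides of a noncharacteristic interface. Impose the linearized boundary conditions of a Lax shock on the traces and a front $\psi$, and assume the uniform Lopatinskii condition. Then smooth data $(f,\mathfrak g)$ vanishing to infinite order at the initial time give a unique smooth solution with the same property. In $L^2$ norms with weight $e^{-\gamma t}$, for large $\gamma$,
$$\gamma\|\dot U\|^2+\|(\dot U,\nabla_{t,y}\psi,\gamma\psi)\|_\partial^2\lesssim\gamma^{-1}\|f\|^2+\|\mathfrak g\|_\partial^2.\tag{6.1}$$
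The constants are uniform under small perturbations of the coefficients in a fixed $C^k$ norm.

**The Nash–Moser theorem** ([13, Part III]). A smooth tame map between tame Fréchet spaces is locally invertible if its derivatives on a neighborhood have a continuous tame family of inverses.

**Proposition 6.1 (Local existence).** *Let $(U_0,\phi_0)$ be piecewise $H^\infty$, with $[U_0^h]=0$. Suppose that it solves (P) to infinite order at a small time $t_1>0$, and that its shock there is as in Lemma 5.2. Then (P) has a piecewise smooth solution for a short time after $t_1$, with the same Taylor series at $t_1$.*

*Proof.* Straighten the front by $x=\xi+\phi$, and work on a short time interval. Consider piecewise $H^\infty$ perturbations that vanish to infinite order at $t_1$ and have $[\dot U^h]=0$. The map sending a perturbation to the errors in (P) is smooth and tame.

The principal part of its derivative decouples. The fluid part is covered by Majda's theorem and Lemma 5.2. The gravitational part is a symmetric hyperbolic Cauchy problem with Lipschitz coefficients on the whole space. As in Step 1 above, it satisfies
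$$\gamma\|\dot U^h\|^2+\|\dot g\|_\partial^2\lesssim\gamma^{-1}\|f\|^2.$$
The remaining interior terms are linear in $(\dot U,\psi,\nabla\psi)$. The remaining boundary terms are linear in $(\dot g,\psi)$. By the last estimate and (6.1), they are small perturbations for large $\gamma$. So a Neumann series inverts the derivative.

The same estimates hold after differentiating tangentially, and in all directions away from the interface. Near the interface, which is noncharacteristic for both blocks, the equations give the normal derivatives. So the inverse preserves piecewise smoothness. Moser's inequalities, applied to the commutators, show that it is tame. The resolvent identity shows that it depends continuously on the background.

By the Nash–Moser theorem, every error close enough to the error $f_0$ of $(U_0,\phi_0)$ is attained. Since $f_0$ vanishes to infinite order at $t_1$, we have $\beta((t-t_1)/\tau)f_0\to f_0$ in $H^\infty$ as $\tau\to0$. For small $\tau$, the corresponding function solves (P) on $[t_1,t_1+2\tau/3]$. ∎

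**Initial data.** We apply this at $t_1=\delta$. Keep the front and the traces of $U^{\rm app}$. Use the equation to compute the Taylor coefficients in $z$ on each side of the shock, and realize them by Borel's lemma. Then do the same for the Taylor coefficients in $t$ at $t=\delta$. The second correction vanishes to infinite order on the shock.

Each coefficient is obtained at the cost of a power of $\delta$, and all derivatives of the error are $O(\delta^\infty)$. With Borel cutoffs chosen independently of $\delta$, both corrections are therefore $O(\delta^\infty)$ in every $C^k$. Proposition 6.1 gives an exact solution such that
$$\text{all derivatives of }W,\ \Xi,\ \psi\text{ at }t=\delta\text{ are }O(\delta^\infty).\tag{6.2}$$
By finite speed of propagation, it equals $U^\pm$ outside the light cones.

## 7. Higher-Order Energy and Transport Estimates

**Proposition 7.1 (Improvement of the bootstrap assumption).** *Assume (B) and (6.2), with $T$ small. Then for all $n$ and $k$,*
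$$|Z^{\le n}\dot{\mathbf j}|\le C_{n,k}t^k,$$
*with constants independent of $\delta$ and $T'$.*

*Proof.* Define
$$\mathsf b_n=|Z^{\le n}(W,\Xi)|+|Z^{\le n-2}\partial_z(W,\Xi)|,$$
$$\mathcal E_n(\gamma)=\gamma^{1/2}\|\mathsf b_n\|_\gamma+\big\|\big(Z^{\le n}W^f,\ Z^{\le n}W^g,\ DZ^{\le n}\psi,\ \gamma Z^{\le n}\psi\big)\big\|_{\gamma,\partial},$$
where $W^g$ is the $g$ component of $W$. Put $\mathcal E_{-1}=0$, and
$$\mathsf q=t^{10}(\mathsf b_3+|Z^{\le3}\psi|)+O(t^\infty),\qquad \mathsf b_n^+=\mathsf b_n+|Z^{\le n}\psi|+\mathsf q.$$

Assume that $Z^{\le n/2+2}\dot{\mathbf j}$ is bounded. By (B), this holds for $n\le20$. We claim that for $\gamma\ge\gamma_n$,
$$\mathcal E_n(\gamma)\le C_n\mathcal E_{n-1}(\gamma+2)+C_n\mathcal E_3(\gamma-8)+C_{n,\gamma}.\tag{7.1}$$
Initial values contribute only to the last constant. Indeed, by (6.2) we may subtract them, multiplied by a cutoff in $t/\delta$.

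**Step 1: the differentiated equation.** We have $\mathcal P(\mathbf j)=0$, $\mathcal P(\mathbf j^{\rm app})\in\mathcal O(t^\infty)$ and $\mathbf j^{\rm app}\in\mathcal O(1)$. Let $|\alpha|=n$, and let $\alpha-i$ denote $\alpha$ with one factor $Z_i$ removed. The chain rule gives
$$\mathcal P'(\mathbf j)Z^\alpha\dot{\mathbf j}+\sum_i\alpha_i\,Z_i(\mathcal P'(\mathbf j))\,Z^{\alpha-i}\dot{\mathbf j}=O\big(|Z^{\le n-2}\dot{\mathbf j}|+|Z^{\le1}\dot{\mathbf j}|^2+t^\infty\big).\tag{7.2}$$
Here we used that each product has at most one factor of order greater than $n/2$. The right side is $O(\mathsf b_n^+)$.

The derivatives of $\mathcal P$ with respect to $U_z$ and $\Theta_z$ are $A^z$ and $-A^zY$. Put
$$\Omega_\beta=\partial_zZ^\beta W-Y\partial_zZ^\beta\Psi.$$
Equation (7.2) at lower orders gives
$$A^z\Omega_\beta=O(\mathsf b_n^+)\qquad(|\beta|<n).\tag{7.3}$$

By (5.3) and (7.3), the first term of (7.2) equals $J\mathbb L(Z^\alpha W-YZ^\alpha\Psi)+O(\mathsf b_n^+)$. Up to $O(\mathsf b_n^+)$, the $i$-th summand equals $\alpha_i$ times
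$$(Z_iA^z)\Omega_{\alpha-i}-A^z(Z_iY)\partial_zZ^{\alpha-i}\Psi.\tag{7.4}$$
This expression has one derivative more than $\mathsf b_n$ controls.

**Step 2: removing the loss.** Put
$$M_i=-\sum_{j\ne4}\chi_jZ_i\Pi_j,\qquad N_i=M_iY+\sum_{j\ne4}\chi_jZ_iY.$$
We first show that
$$Z_iA^z=A^zM_i+O(1)A^z+O(\chi).\tag{7.5}$$
On $I_j$, $j\ne4$, differentiate the identity $A^z\Pi_j=k_j\chi A^0\Pi_j$, and use $I-\Pi_j=O(1)A^z$. On $I_4$, both $A^z-A^x_*$ and its $Z$ derivatives are $O(d)$, and $|(A^z)^{-1}|\lesssim1/d$. Also $Z_iA^x_*=O(1)A^x_*$, because $\ker A_*^x$ does not depend on $y$. Elsewhere $\chi$ is bounded away from zero. This proves (7.5).

By (7.3) and (7.5), the expression (7.4) equals
$$A^z\big(M_i\partial_zZ^{\alpha-i}W-N_i\partial_zZ^{\alpha-i}\Psi\big)+O(\mathsf b_n^+).$$

Next, on $I_j$ write $Y=Y_j+Y_j^\perp$, with $Y_j=\Pi_jY$. The equation gives
$$Y_j^\perp=-\sum_{k\ne j}\ell_k^{-1}\Pi_k(\mathsf ZU+t\mathsf C),\tag{7.6}$$
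which contains no $z$ derivative. On $I_j$ we have $N_i=\Pi_jZ_iY+Z_iY_j^\perp$. Since $A^z\Pi_j\partial_z=k_jA^0\Pi_jZ_3$, it follows that $A^z\partial_zN_i$ is bounded. The quantities $\partial_zM_i$, $ZM_i$ and $ZN_i$ are bounded by (B).

Consequently the corrected unknown
$$G_\alpha=Z^\alpha W-YZ^\alpha\Psi+\sum_i\alpha_i\big(M_iZ^{\alpha-i}W-N_iZ^{\alpha-i}\Psi\big)$$
satisfies
$$\mathbb LG_\alpha=O(\mathsf b_n^+)\quad(n\ge1),\qquad \mathbb LG_0=O(|G_0|+\mathsf q).\tag{7.7}$$

Apply Proposition 5.1 to $G_\alpha$ and the trace of $Z^\alpha\Psi$. If $Z^\alpha$ contains $Z_3$, all traces vanish. Otherwise, both solutions satisfy $\mathcal B=0$, and $\mathcal B$ does not involve $K$. So for $n\ge1$,
$$|\mathrm d\mathcal B(Z^\alpha W,Z^\alpha\psi)|\lesssim|Z^{\le n-1}(W^f,W^g)|+|Z^{\le n}\psi|.$$
We also have $|Z^{\le n}\psi|\lesssim t^{-5/4}(|DZ^{\le n-1}\psi|+|\psi|)$. Hence these boundary terms, and the $\psi$ terms in (7.7), contribute at most $C\mathcal E_{n-1}(\gamma+2)$. For $n=0$ the boundary error is quadratic, and it contributes $C\mathcal E_0(\gamma-8)$.

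Using (5.4) to return from $G_\alpha$ to $Z^\alpha W$, we have bounded $\gamma^{1/2}\|Z^{\le n}W\|_\gamma$ and the boundary part of $\mathcal E_n$. The bound is the right side of (7.1), plus
$$C_n\big(\|\mathsf b_n\|_\gamma+\gamma^{1/2}\|Z^{\le n}\Xi\|_\gamma\big).$$

**Step 3: the surfaces and the normal derivatives.** Put $b_j^a=-\partial\lambda_j/\partial q_a$. Differentiating (5.1) gives
$$\Big(Z_0+t\sum_{j\neq4}\chi_jb_j^aZ_a\Big)Z^\alpha\Xi=O(\mathsf b_n+\mathsf q).$$
Hence $\gamma\|Z^{\le n}\Xi\|_\gamma\lesssim\|\mathsf b_n+\mathsf q\|_\gamma+C_{n,\gamma}$.

It remains to estimate $Z^{\le n-2}\partial_z(W,\Xi)$. Away from the points $z_j$ it is $O(\mathsf b_{n-1})$, since $\partial_z=\chi^{-1}Z_3$. On $I_4$ it is $O(t^{-1/2}\mathsf b^+_{n-1})$, by (7.3).

On $I_j$, $j\ne4$, differentiate the equation in $x$. This gives
$$\mathsf ZY+J^{-1}\sum_k\ell_k\Pi_k\partial_zY=\text{a smooth function of }(t,y,Z^{\le1}U,Z^{\le1}\Theta,Y).$$
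Apply $\Pi_j$, and use (5.2), (7.6) and the identity $\Pi_j\mathsf A^a\Pi_j=b_j^a\Pi_j$. Also differentiate (5.2) in $z$. We obtain the transport system
$$(Z_0+tb_j^aZ_a+k_jJ^{-1}Z_3)Y_j=H_1,\qquad (Z_0+tb_j^aZ_a)J=H_2.\tag{7.8}$$
Here $H_1,H_2$ are smooth functions of $(t,y,Z^{\le2}U,Z^{\le2}\Theta,Y_j,J)$ and of fixed functions in $\mathcal O(1)$.

The approximate solution satisfies (7.6) and (7.8) up to $\mathcal O(t^\infty)$. Indeed, the only error that is differentiated in $z$ is $E_j$, which lies in $\mathcal L(t^\infty)$ on $I_j$. Its defining equation contains the same coefficient $\tilde\ell_j^{\rm app}=k_j\chi$.

Subtract the two systems, apply $Z^{\le n-2}$, and cut off inside $I_j$. The transport energy estimate gives, near $z_j$,
$$\gamma\|Z^{\le n-2}(Y_j-Y_j^{\rm app},J-J^{\rm app})\|_\gamma\lesssim\|\mathsf b_n\|_\gamma+C_{n,\gamma}.$$
By (7.6) and $U_z=JY$, these differences control $Z^{\le n-2}\partial_z(W,\Xi)$ up to $O(\mathsf b_{n-1}+t^\infty)$.

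Combining Steps 2 and 3, and absorbing $C_n\|\mathsf b_n\|_\gamma$ for large $\gamma$, proves (7.1).

**Step 4: conclusion.** Using (7.1) for $n=0,1,2,3$ gives
$$\mathcal E_3(\gamma)\le C\mathcal E_3(\gamma-2)+C_\gamma\le CT^2\mathcal E_3(\gamma)+C_\gamma.$$
So, for small $T$, $\mathcal E_3(\gamma)$ is bounded for every large $\gamma$. Then (7.1) bounds $\mathcal E_n(\gamma)$ for $n\le20$.

The one-dimensional Sobolev inequality in each of $\log t,z,y^1,y^2$ now gives $Z^{\le n-5}(W,\Psi)=O(t^\infty)$. Integrate the differentiated system (7.8) along characteristics, and solve the equation for $U_z$ on $I_4$. This gives $Z^{\le n-7}\dot{\mathbf j}=O(t^\infty)$.

For $n>20$ we have $n/2+2\le(n-1)-7$. So the result at order $n-1$ supplies the hypothesis at order $n$, and the induction needs no further restriction on $T$. ∎

## 8. Proof of the Main Theorem

### 8.1 Proof of Theorem 3.4

**Existence.** Decrease $T$ so that Proposition 7.1 improves (B) by a factor $\frac12$. For small $\delta$, the solution of Section 6 satisfies (B) initially.

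Suppose that it exists and satisfies (B) on $[\delta,T')$, with $T'<T$. Near the shock all its derivatives are bounded, by Proposition 7.1 and the equation. Elsewhere it is Lipschitz, so the usual energy estimates for symmetric hyperbolic systems bound all derivatives, with constants depending on $\delta$. It therefore extends smoothly to $t=T'$, and beyond by Borel's lemma and Proposition 6.1. The solution of (5.1) continues as well, since its second $y$ derivatives are bounded. Thus the solution exists on $[\delta,T]$.

All bounds in Propositions 4.3 and 7.1 are uniform in $\delta$. Along a sequence $\delta\to0$, the six surfaces converge smoothly for $t>0$. The solutions converge locally uniformly on each side of the shock, with bounded gradients. The limit solves (P). By (5.2), the five surfaces other than the shock are characteristic.

The limiting coordinate $z$ differs from that of Definition 3.3 by a function in $\mathcal L(t^\infty)$ that vanishes at every $z_j$. By (3.2), this change of variable preserves our classes. So the limit is a regular development.

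**Uniqueness.** The difference of two regular developments lies in $\mathfrak X^{5/6}$. By Lemmas 4.1 and 4.2, it lies in every $\mathfrak X^k$.

Let $\Theta$ belong to the first development, and let $t\psi$ be the difference of the shock fronts. Express the second development in the coordinates $\Theta+\chi_4\psi$. The difference $W$ is $O(t^\infty)$, and on the support of $\chi_4$ so are all its derivatives. Off this support, the Lipschitz bounds give $\mathbb LW=O(|W|)$.

On the support of $\chi_4$, use (5.3). Since $\mathcal P$ is affine in the derivatives of $U$, the function $G=W-\chi_4\psi Y$ satisfies
$$\mathbb LG=O(|G|)+O(t^\infty)(|W|+|Z^{\le1}\psi|).$$
Similarly,
$$\mathrm d\mathcal B(W,\psi)=O(t^\infty)(|W^f|+|W^g|+|Z^{\le1}\psi|).$$
The proof of Proposition 5.1 applies with a regular development as background. Cut off at $t=\delta$, apply it, and let $\delta\to0$. For large $\gamma$ and small $T'$, the right side is absorbed. Hence $G=0$ and $\psi=0$. ∎

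### 8.2 Proof of Theorem 1.2

Join the regular development to the given solution on $t\le0$. Work in a small domain of dependence on which the equations were not modified.

By (2.5), the gravitational components of $U^\pm$ have bounded gradients. We have $V\in\mathcal L(t)$, and $Y^h=O(t)$ near the shock. Since $[U^h]=0$, the pair $(g,K)$ is Lipschitz on a full neighborhood of the crease. By (2.4), $K=\partial g$. Thus $g\in C^{1,1}$, and (2.2) holds almost everywhere.

The fluid equations hold off the shock, the jump conditions hold on it, and $U$ is continuous at $t=0$. So the conservation laws hold in distributions. The contracted Bianchi identity holds in distributions for $C^{1,1}$ metrics, by mollification. Applying it to (2.2) gives
$$\nabla^\alpha\nabla_\alpha\mathcal H_\nu+\mathrm{Ric}_\nu{}^\alpha\mathcal H_\alpha=0.$$
Here $\mathcal H$ is Lipschitz and vanishes for $t<0$. Finite-energy solutions of wave equations with Lipschitz principal part and bounded lower-order coefficients are unique. Hence $\mathcal H=0$, which proves assertion 1.

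The surface $z=z_5$ is noncharacteristic for the Euler equations and for (2.2). These equations express the normal derivatives there through tangential ones, so the solution is smooth across it. The rest of assertion 2 is contained in Definition 3.3.

By (2.5) and (3.4),
$$\lambda_4(U_l)-\phi_t=\sqrt t+O(t),\qquad \lambda_4(U_r)-\phi_t=-\sqrt t+O(t),\qquad |[p]|\approx\sqrt t.$$
In particular, Lax's inequalities hold.

Since $g$ is continuous, the jump conditions at each point are those of special relativity. Put $\mathsf V=(\varrho+p)/\mathfrak n^2$. For weak shocks, the Taub adiabat gives (see [8, 23])
$$[s]=\frac{\mathfrak n\,\partial_p^2\mathsf V}{12\theta(\varrho+p)}[p]^3+O([p]^4).$$
Genuine nonlinearity means $\partial_p^2\mathsf V\ne0$, and Lax's inequalities mean $[p]\,\partial_p^2\mathsf V>0$. This proves assertion 3. Assertion 4 follows from Theorem 3.4. ∎

## 9. Creases without Symmetry

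**Proposition 9.1 (Examples).** *Suppose that the equation of state is analytic and that the acoustic speeds are genuinely nonlinear at some state. Then, for every $\kappa>0$, (1.1) has solutions with a closed nondegenerate crease. Up to scaling, their fluid variables on a timelike hypersurface can be any sufficiently small analytic perturbation of those of a plane simple wave.*

*Proof.* We use Leray's method of uniformization. Seek $x=\mathcal X(t,u,y)$ and $U=\mathcal U(t,u,y)$ with
$$\mathcal X_t=\lambda_4,\qquad\Pi_4\mathsf S=0,\qquad \Pi_j\mathcal U_u=\frac{\mathcal X_u}{\lambda_4-\lambda_j}\Pi_j\mathsf S\quad(j\ne4).\tag{9.1}$$
Here $\mathsf S=\mathcal U_t+\mathsf A^a\mathcal U_a+\mathsf C$ and $q=\nabla_y\mathcal X$. Wherever $\mathcal X_u\ne0$, these equations imply the differential equations in (P). Near $\mathcal X_u=0$, they can be solved for the derivatives transverse to $\{u=t\}$.

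For $\kappa=0$, a solution is given by the Minkowski metric, a simple wave parametrized by $\lambda_4=-u$, and $\mathcal X=u^3-tu$. The image of $\{u=t\}$ is the timelike hypersurface $\mathcal S=\{x=t^3-t^2\}$.

Take $\kappa$ small, and perturb the fluid data on $\mathcal S$ analytically and periodically in $y$. Solve the Gauss and Codazzi constraints on $\mathcal S$ for a conformal factor of the induced metric $\bar g$ and for the three components of $k-(\operatorname{tr}k)\bar g$ with a $t$ index, where $k$ is the second fundamental form. These constraints form a Cauchy–Kovalevskaya system in $t$. Complete the data for $(g,K)$ in the usual way, so that $\mathcal H=0$ on $\mathcal S$.

The Cauchy–Kovalevskaya theorem gives an analytic solution of (9.1) near $\{t=u=0\}$, close to the simple wave. Near points of $\mathcal S$ where $\mathcal X_u\ne0$, the constraints propagate, so $K=\partial g$ and $\mathcal H=0$ there. By analyticity, these identities hold wherever $\mathcal X_u\neq0$.

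The set $\mathcal X_u=\mathcal X_{uu}=0$ is a graph over $\mathbb T^2$ close to $\{t=u=0\}$. On it, $\mathcal X_{tu}<0<\mathcal X_{uuu}$ and $\partial_uU^f\ne0$. The analytic cubic normal form of [7] is unique, so it holds globally in $y$. It gives the coordinates of Definition 1.1. The new hypersurface $\{t=0\}$ is close to the old one, and is therefore spacelike. Finally, multiplying $g$ by a constant changes $\kappa$ to any positive value. ∎
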